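# Localization of Phonons in Pinned Elastic Media by the Rice Method

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article studies the small vibrations of an elastic lattice around its ground state in a stationary Gaussian pinning potential. They are governed by a random Schrödinger operator, the Hessian at the global minimum, whose potential is produced by a non-convex optimization over the whole sample. The physical theory of pinned media rests on the prediction that the low-frequency modes are localized, with a localization length that stays bounded as the frequency vanishes. We prove this prediction for scalar displacements, in every dimension and at every disorder strength, in the form of exponential dynamical localization. We also prove Poisson statistics for these modes, outside a set of frequencies of vanishing measure. All frequencies are localized at strong disorder, and the infinite chain has pure point spectrum at every disorder strength. The proofs start from a Rice formula for the law of the Hessian and use no mixing property of the ground state.

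**MSC:** Primary 82B44, 60G15; secondary 47B80, 60G55.

**Keywords:** Anderson localization, elastic manifold, Gaussian process, Kac-Rice formula.

## 1. Introduction

### 1.1 Vibrations around a disordered ground state

A standard model of an elastic medium pinned by impurities is the energy
$$
H(u)=\frac12\sum_{\{x,y\}:\,x\sim y}(u_x-u_y)^2+\frac\mu2\sum_x u_x^2+\sum_xV_x(u_x). \tag{1}
$$
Here $u_x\in\mathbb R$ is the displacement of the site $x$ of a $d$-dimensional lattice, the $V_x$ are independent stationary Gaussian processes, and $\mu>0$ is a weak confinement. A random sinusoid $V_x$ gives a lattice version of the Fukuyama–Lee model of charge density waves [15]. A potential with short-range correlations gives the elastic interface in a random environment [11, 16].

Let $\widehat u$ be the global minimizer of $H$ and let $A=H''(\widehat u)$. Small oscillations solve $\ddot w=-Aw$. The eigenvectors of $A$ are the *phonons*, and its eigenvalues are their squared frequencies $\omega^2$. Without impurities, phonons are plane waves. Two questions arise in the pinned medium.

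- *Are the low-frequency phonons localized, on a length that remains bounded when $\omega\to0$ and $\mu\to0$?*
- *Do their frequencies behave like those of independent oscillators?*

Physicists expect positive answers. Both properties are assumed when Gurarie and Chalker [18, Sections III A and IV B] reduce a disordered medium to independent anharmonic oscillators. In dimension one they are supported by analytical arguments and simulations [5, 14, 18]. Localized soft modes have also been observed numerically for a driven line [9]. For displacements with infinitely many components, Fyodorov and Le Doussal [16] compute the averaged resolvent of $A$ by the replica method and find exponential decay at the spectral edge. They describe the case of few components as analytically challenging.

Rigorous work on this model has addressed the roughness and energy of the ground state [11], and the mean number of critical points when there are many components [7]. The latter problem is studied for the chain in [17]. We know of no earlier proof of localization for $A$.

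### 1.2 A comparison with the Anderson model

The Hessian has the form $A=-\Delta+\mu+a$, with $a_x=V_x''(\widehat u_x)$. For independent $a_x$, localization near the bottom of the spectrum is classical [4], and Poisson statistics are due to Minami [20]. Dependent potentials are treated in [2, 13] under uniform assumptions on their conditional laws, mainly at large disorder or extreme energies.

These results do not cover $A$. Each $a_x$ depends on all the impurities, and we have no mixing estimate for this field. Moreover, minimization forces $A\succeq0$ although the $a_x$ take both signs. The usual starting point at a band edge is a Lifshitz tail, whereas here the density of states is expected to vanish only like a power [5, 18].

We use an idea of Azaïs, De Castro and Mourareau [6], which has an antecedent in [24]. To build an exact test, they regress a Gaussian process on its value at a critical point. Global optimality of that point becomes a one-sided constraint on the regressor. By the Rice formula, the conditional density of the maximum is then a Gaussian density, times a determinant, times the indicator of a half-line.

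Here we regress every $V_x$ on its curvature. There is one regressor per site, and the half-line becomes a convex increasing set.

### 1.3 Contribution

We show that the density of $a$ with respect to an i.i.d. Gaussian field is *nondecreasing* and *log-concave*, and contains the factor $\det A$ (Proposition 1). Each property takes over one role of independence.

- Monotonicity allows spectral averaging at many sites at once.
- The determinant cancels the pole of the Green function. The constraint $A\succeq0$ then generates a positive mass, which replaces the Lifshitz tail.
- Log-concavity gives concentration, which replaces mixing in the proof of Poisson statistics.

The two questions are answered by Theorems 5 and 8. The localization bound depends only on $d$ and on the variance of $V_x''$. It is uniform in the volume and in the confinement, and it covers periodic and non-periodic potentials alike.

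### Outline

Section 2 fixes the assumptions. Section 3 computes the law of the Hessian and derives the main estimates. The localization results are stated in Section 4 and proved in Appendix A. Appendix B states the results (F1)–(F5) that we quote from the literature.

## 2. Notations and problem formulation

### 2.1 The ground state and its Hessian

Let $D=(\mathbb Z/N\mathbb Z)^d$ with $d\ge1$ and $N\ge3$, and let $n=N^d$. We write $|x-y|$ for the $\ell^\infty$ distance on $D$ and $x\sim y$ for nearest neighbors. Set $L=-\Delta+\mu$, where $(\Delta u)_x=\sum_{y\sim x}(u_y-u_x)$. Then $H(u)=\frac12\langle u,Lu\rangle+\sum_xV_x(u_x)$. We assume throughout:

**$(\mathbf A_{\rm pot})$** The $V_x$, $x\in D$, are i.i.d. centered stationary Gaussian processes on $\mathbb R$ with $\mathcal C^2$ paths and covariance function $\Gamma$, and $\sigma^2:=\operatorname{Var}V_x''(0)>0$.

**$(\mathbf A_{\rm mass})$** One has $e^{-n}\le\mu\le1$.

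By the Borel–Cantelli lemma, $V_x(u)=o(|u|)$ almost surely, so $H$ attains its minimum. We show below that the minimizer $\widehat u$ is almost surely unique. Identifying a vector with a diagonal matrix, we set
$$
a_x:=V_x''(\widehat u_x),\qquad A:=L+a .
$$
Let $\mathsf Z$ be a standard normal variable. We use the constants
$$
b:=2d+1,\qquad h:=\frac{\sigma}{8+2\log(b+\sigma)},\qquad m^2:=\mathbb E[\sigma\mathsf Z\mid\sigma\mathsf Z>-b],\qquad \kappa:=\frac{2d}{2d+m^2}.
$$
Note that $m^2>0$, that $\kappa<1$, and that $h\to\infty$ as $\sigma\to\infty$.

### 2.2 Green functions and eigenfunction correlators

For $U\subset D$, let $A_U$ be the principal submatrix of $A$ on $U$. For $z\in\mathbb C$, let $G^U_z=(A_U-z)^{-1}$. We extend it by zero outside $U$, and set it to zero if the inverse does not exist.

Proposition 1 shows that $a$ has a density. Hence the inverse exists almost surely for each fixed $z$, and the eigenvalues $\lambda_i$ of $A$ are almost surely simple. With $\varphi_i$ the normalized eigenvectors, define
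$$
Q_I(x,y):=\sum_{i:\,\lambda_i\in I}|\varphi_i(x)\varphi_i(y)| .
$$
This quantity bounds $|f(A)(x,y)|$ for every $f$ with $|f|\le\mathbf 1_I$. In particular it bounds the wave propagator $\cos(t\sqrt A)\mathbf 1_I(A)$ at all times. *Exponential dynamical localization* in $I$ means that $\mathbb E\,Q_I(x,y)$ decays exponentially in $|x-y|$, uniformly in the volume.

## 3. The Rice method: the law of the Hessian

### 3.1 Computing the joint law

For $t\in\mathbb R^D$, let $V^t=(V_x(t_x+\cdot))_{x\in D}$, which has the same law as $V$. Define
$$
\widetilde V_x(s):=V_x(s)-V_x(0)-sV_x'(0),\qquad
\mathcal E_V(w):=\frac12\langle w,Lw\rangle+\sum_x\widetilde V_x(w_x),
$$
and let $\mathcal K:=\{V:\ \mathcal E_V(w)\ge0\text{ for all }w\in\mathbb R^D\}$. We derive the Rice formula directly from the area formula. The shift symmetry used here is also the basis of [11].

- At a critical point $u$ one has $H(u+w)-H(u)=\mathcal E_{V^u}(w)$. Hence $u$ is a ground state for the potential $V^\theta$ if and only if $t=u+\theta$ satisfies
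$$
V^t\in\mathcal K\qquad\text{and}\qquad\Psi(t):=t+L^{-1}\big(V_x'(t_x)\big)_x=\theta .
$$

- For such a $t$, the vector $Lt$ is a subgradient at $\theta$ of the finite convex function
$$
\theta\mapsto\max_{s}\Big[\langle\theta,Ls\rangle-\tfrac12\langle s,Ls\rangle-\sum_xV_x(s_x)\Big].
$$
So $t=t(\theta)$ is unique for almost every $\theta$. By stationarity and Fubini's theorem, $\widehat u$ is almost surely unique.

- Let $F\ge0$ be measurable and let $g$ be a probability density on $\mathbb R^D$. On $\mathcal K$ one has $L+V''(0)\succeq0$. The area formula for the $\mathcal C^1$ map $\Psi$ therefore gives
$$
\int g(\theta)F(V^{t(\theta)})\,d\theta=\int g(\Psi(t))\,F(V^t)\,\mathbf 1_{\mathcal K}(V^t)\,\frac{\det(L+(V^t)''(0))}{\det L}\,dt .
$$
Take expectations, use stationarity, and note that $\int g(t+L^{-1}V'(0))\,dt=1$. This yields
$$
\mathbb E\,F(V^{\widehat u})=\frac1{\det L}\,\mathbb E\big[F(V)\det(L+V''(0))\,\mathbf 1_{\mathcal K}(V)\big]. \tag{2}
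$$
The same proof applies to any positive definite $L$, and when some of the $V_x$ are replaced by zero.

- Regress $\widetilde V_x$ on $V_x''(0)$. This gives $\widetilde V_x(s)=V_x''(0)\beta(s)+R_x(s)$, where $(R_x)_x$ is independent of $V''(0)$ and
$$
\beta(s)=\frac{\Gamma''(s)-\Gamma''(0)}{\sigma^2}=\frac{\mathbb E\,(V_x'(s)-V_x'(0))^2}{2\sigma^2}\ \ge0. \tag{3}
$$
For $\alpha\in\mathbb R^D$, set
$$
\Pi(\alpha):=\mathbb P\Big\{\forall w\in\mathbb R^D,\ \ \tfrac12\langle w,Lw\rangle+\sum_x\big[\alpha_x\beta(w_x)+R_x(w_x)\big]\ge0\Big\}.
$$

Let $p_\sigma$ denote the density of $\mathcal N(0,\sigma^2\mathrm{Id})$ on $\mathbb R^D$.

**Proposition 1.** *The vector $a$ has density $q\,p_\sigma$, where*
$$
q(\alpha)=\frac{\det(L+\alpha)}{\det L}\,\mathbf 1_{\{L+\alpha\succ0\}}\,\Pi(\alpha).
$$
*Both $\Pi$ and $q$ are log-concave, and nondecreasing in each coordinate.*

*Proof.* The formula follows from (2) by conditioning on $V''(0)$. The function $\Pi$ is nondecreasing by (3).

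The constraints defining $\Pi$ are affine in the pair $(\alpha,R)$. If we keep finitely many vectors $w$, the resulting probability is log-concave in $\alpha$ by Prékopa's theorem. Letting the finite set increase to a dense subset of $\mathbb R^D$ shows that $\Pi$ is log-concave.

Finally, the determinant is increasing and log-concave on the positive definite cone. ∎

### 3.2 Averaging without independence

**Lemma 2.** *Let $F\ge0$ be a Borel function on $\mathbb R^D$. For every $t\in[0,\infty)^D$,*
$$
\mathbb E\,F(a)\le\mathbb E\big[e^{\langle t,a\rangle/\sigma^2}F(a-t)\big]. \tag{4}
$$
*For $S\subset D$ and $0<\tau\le\sigma$, let $\bar F(\alpha)$ be the average of $F(\alpha-t)$ over $t\in[0,\tau]^S$, with $t=0$ off $S$. Then*
$$
\mathbb E\,F(a)\le\mathbb E\big[e^{\tau\sigma^{-2}\sum_{x\in S}|a_x|}\,\bar F(a)\big]
\qquad\text{and}\qquad
\mathbb E\,e^{\tau\sigma^{-2}\sum_{x\in S}|a_x|}\le e^{|S|\tau/h}. \tag{5}
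$$

*Proof.* We have $q(\alpha-t)\le q(\alpha)$ and $p_\sigma(\alpha-t)\le e^{\langle t,\alpha\rangle/\sigma^2}p_\sigma(\alpha)$. A translation of the integration variable gives (4). Averaging over $t$ gives the first bound in (5).

Let $\bar a=\mathbb E|a_x|/\sigma$. It does not depend on $x$, and it is finite because $q$ has polynomial growth. By the matrix-tree theorem, the product of the nonzero eigenvalues of $-\Delta$ is at least $1$. Thus $\det L\ge\mu\ge e^{-n}$, and Hadamard's inequality gives
$$
\log q(a)\le n+\sum_x\log(b+|a_x|).
$$
On the other hand, Jensen's inequality gives
$$
\mathbb E\Big[\sum_x\frac{|a_x|}\sigma-\log q(a)\Big]\le\log\int e^{\sum_x|\alpha_x|/\sigma}p_\sigma(\alpha)\,d\alpha\le2n .
$$
It follows that
$$
\bar a\le3+\log(b+\sigma\bar a)\le3+\log(b+\sigma)+\log(1+\bar a).
$$
Since $\log(1+\bar a)\le\bar a/2+1/2$, we get $\bar a+1\le\sigma/h$.

The function $\alpha\mapsto\sum_S|\alpha_x|$ is $\sqrt{|S|}$-Lipschitz. By (F1), the logarithm of the last expectation in (5) is at most $|S|(\tau\bar a/\sigma+\tau^2/2\sigma^2)\le|S|\tau/h$. ∎

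Taking $S=\{x\}$ and $\tau=h$ in (5) and using (F2), we obtain a Wegner estimate. For every $U\subset D$, $x\in U$ and Borel set $I$,
$$
\mathbb E\,\mathbf 1_I(A_U)(x,x)\le\frac eh\,|I|. \tag{6}
$$
Products of Green functions are controlled in the same way. Let $C_1:=e^2C_0h^{-1/2}$, where $C_0$ is the absolute constant of (F3).

**Lemma 3.** *Let $U_0,\dots,U_k\subset D$, and let $v_i,u_i\in U_i\setminus\bigcup_{j>i}U_j$. For every $z\in\mathbb C$,*
$$
\mathbb E\prod_{i=0}^k|G_z^{U_i}(v_i,u_i)|^{1/2}\le C_1^{\,k+1}.
$$

*Proof.* Apply (5) with $\tau=h$ and $S=\bigcup_i\{v_i,u_i\}$. Only the factor $i=0$ depends on $t_{v_0}$ and $t_{u_0}$. By (F3), its average over these variables is at most $C_0h^{-1/2}$, whatever the other variables are. Continuing with $i=1,\dots,k$ gives $\bar F\le(C_0h^{-1/2})^{k+1}$. It remains to note that $|S|\le2(k+1)$. ∎

### 3.3 The mass generated by stability

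**Proposition 4.** *For every $U\subset D$ and $x,y\in U$, almost surely $G^U_0(x,y)\ge0$ and*
$$
\mathbb E\big[G^U_0(x,y)\,\big|\,a_{D\setminus U}\big]\le m^{-2}\kappa^{|x-y|}.
$$

*Proof.* Almost surely, $A_U$ is positive definite with nonpositive off-diagonal entries. Its inverse therefore has nonnegative entries. These entries are integrable. Indeed, $G_0^U(x,y)\det A_U$ is a cofactor and $\det A\le\det A_U\prod_{w\notin U}A(w,w)$, so $G_0^U(x,y)\,q$ has polynomial growth.

Regard $G_0^U(x,y)\,q$ as a function $g(a_x)$, the other coordinates being fixed. If $A_{D\setminus\{x\}}$ is not positive definite, then $g=0$. Otherwise, let $\mathbf n$ be the indicator vector of the neighbors of $x$, and set
$$
r_U:=-L(x,x)+\sup_{f\in\mathbb R^{U\setminus\{x\}}}\big[2\langle\mathbf n,f\rangle-\langle f,A_{U\setminus\{x\}}f\rangle\big].
$$
This quantity increases with $U$, so $r_D\ge r_U\ge-b$. By the Schur complement formula, $A\succ0$ if and only if $a_x>r_D$. In that case
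$$
\det A=(a_x-r_D)\det A_{D\setminus\{x\}},\qquad G_0^U(x,y)=\frac{c}{a_x-r_U},
$$
where $c\ge0$ does not depend on $a_x$. Up to a nonnegative constant factor,
$$
g(a_x)=\frac{a_x-r_D}{a_x-r_U}\,\mathbf 1_{\{a_x>r_D\}}\,\Pi(a).
$$
Thus $g$ is nondecreasing and vanishes on $(-\infty,-b]$.

Two nondecreasing functions of one real variable are nonnegatively correlated. Apply this under the law of $\sigma\mathsf Z$ conditioned on $\sigma\mathsf Z>-b$. It gives $\mathbb E[\sigma\mathsf Z\,g(\sigma\mathsf Z)]\ge m^2\,\mathbb E\,g(\sigma\mathsf Z)$. Writing $M=\mathbb E[G_0^U\mid a_{D\setminus U}]$ and integrating over the other coordinates in $U$, we obtain
$$
\mathbb E\big[a_xG_0^U(x,y)\,\big|\,a_{D\setminus U}\big]\ge m^2M(x,y).
$$
Now take conditional expectations in $A_UG^U_0=\mathrm{Id}$, and drop the nonnegative term $\mu M(x,y)$:
$$
(2d+m^2)M(x,y)\le\mathbf 1_{\{x=y\}}+\sum_{x'\sim x}M(x',y).
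$$
Iterating this inequality gives
$$
M(x,y)\le\sum_{k\ge|x-y|}\frac{(2d)^k}{(2d+m^2)^{k+1}}=m^{-2}\kappa^{|x-y|}.\qquad∎
$$

**Remark 1.** A Schrödinger operator with a positivity constraint and the weight $(\det A)^{-1/2}$ appears in the study of reinforced walks [21]. For the corresponding sigma model, exponential decay at strong disorder is proved in [12]. Here the exponent of the determinant is $+1$. This is what makes $g$ monotone, at every disorder strength.

## 4. Applications to the localization of phonons

### 4.1 Dynamical localization

We can now answer the first question.

**Theorem 5.** *For every $d\ge1$ and $\sigma>0$, there are $E_0,\gamma,C\in(0,\infty)$, depending only on $d$ and $\sigma$, with the following property. Under $(\mathbf A_{\rm pot})$ and $(\mathbf A_{\rm mass})$, for all $x,y\in D$,*
$$
\mathbb E\sum_{i:\,\lambda_i\le E_0}|\varphi_i(x)\varphi_i(y)|\le Ce^{-\gamma|x-y|}.
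$$
*Moreover, there is $\sigma_0(d)$ such that one may take $E_0=\infty$ when $\sigma\ge\sigma_0(d)$.*

Since $E_0$ does not depend on $\mu$, the next result shows that the theorem concerns a positive fraction of the modes as soon as $\mu<E_0$.

**Proposition 6.** *Fix $d$, $\Gamma$, $\mu\in(0,1]$ and $E>\mu$. There is $c>0$ such that $\mathbb E\,\#\{i:\lambda_i\le E\}\ge cn$ for all large $N$.*

To pass to infinite volume, extend $a$ periodically to $\mathbb Z^d$ and let $\mu=\mu_N\to\mu_\infty\in[0,1]$. By (5), the laws of $a$ are tight in $\mathbb R^{\mathbb Z^d}$. Let $a^\infty$ have any of their limit laws, and set $A_\infty=-\Delta+\mu_\infty+a^\infty$ on $\ell^2(\mathbb Z^d)$.

**Corollary 7.** *Almost surely, $A_\infty$ has only pure point spectrum in $[0,E_0)$. If $\sigma\ge\sigma_0(d)$, or if $d=1$, its whole spectrum is almost surely pure point.*

### 4.2 Poisson statistics

For an energy $E$, define the rescaled eigenvalue process and its mean density by
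$$
\xi_{N,E}:=\sum_i\delta_{n(\lambda_i-E)},\qquad\rho_N(E):=\mathbb E\,\xi_{N,E}([0,1]).
$$
Let $J=[0,E_0]$, with the finite $E_0$ constructed in the proof of Theorem 5. If $\sigma\ge\sigma_0(d)$, then $J$ may be any bounded interval.

**Theorem 8.** *Fix $d$ and $\Gamma$, and let $\mu=\mu_N$ satisfy $(\mathbf A_{\rm mass})$. There are Borel sets $\mathcal G_N\subset J$ with $|J\setminus\mathcal G_N|\to0$ such that, for every bounded Borel set $B\subset\mathbb R$,*
$$
\sup_{E\in\mathcal G_N}d_{\rm TV}\Big(\xi_{N,E}(B),\ \mathrm{Poisson}\big(\rho_N(E)|B|\big)\Big)\xrightarrow[N\to\infty]{}0 .
$$
*If $E_N\in\mathcal G_N$ and $\rho_N(E_N)\to\rho$ along a subsequence, then $\xi_{N,E_N}$ converges in law along it to the Poisson process of intensity $\rho$.*

By (6), $\rho_N\le e/h$. For fixed $\mu<E_0$, Proposition 6 then shows that $\rho_N$ stays bounded away from zero on a subset of $[0,E_0]$ whose measure is bounded below.

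The proofs of these four statements are given in Appendix A.

### Discussion

At weak disorder, $m^2$ is exponentially small in $\sigma^{-2}$. Our bound on the localization length is then much larger than the Larkin length, which is the expected scale in low dimension.

The positivity of $G_0^U$ relies on the displacement being scalar, so vector displacements are not covered. We also do not know whether the exceptional set of Theorem 8 can be removed.

## Appendix A. Proofs

### A.1 Decay of fractional moments

We follow the fractional moment method [2] and the finite-volume expansion of [3]. Instead of factorizing expectations at each step, we expand completely and apply Hölder's inequality once.

**Lemma 9.** *There are $E_1,\gamma_1,C>0$, depending only on $d$ and $\sigma$, such that*
$$
\mathbb E\,|G_z^U(x,y)|^{1/6}\le Ce^{-\gamma_1|x-y|}
$$
*for all $U\subset D$, $x,y\in U$ and complex $z$ with $|z|\le E_1$. For $\sigma\ge\sigma_0(d)$, the bound holds for all $z\in\mathbb C$.*

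*Proof.* We omit the index $z$ unless it is zero.

*The expansion.* Fix an integer $\ell\ge1$. Let
$$
W=\{w\in U:|w-x|<\ell\},\qquad\overline W=\{w\in U:|w-x|\le\ell\}.
$$
If $|x-y|>\ell$, two applications of the resolvent identity give
$$
G^U(x,y)=\sum G^W(x,p)\,G^U(v,u)\,G^{U\setminus\overline W}(x',y).
$$
The sum runs over the pairs of edges $p\sim v$ and $u\sim x'$ with $p\in W$, $v,u\in\overline W\setminus W$ and $x'\in U\setminus\overline W$. It has at most $K:=(2d)^2(2\ell+1)^{2d}$ terms. In each of them $|p-x|=\ell-1$ and $|x'-x|=\ell+1$.

Apply the identity again to the last factor, and repeat, for a total of $k=\lfloor|x-y|/(\ell+1)\rfloor$ steps. Then $G^U(x,y)$ is a sum of at most $K^k$ terms of the form
$$
\prod_{i=0}^{k-1}X_i\prod_{i=0}^kY_i,\qquad X_i=G^{W_i}(x_i,p_i),\qquad Y_i=G^{U_i}(v_i,u_i).
$$
The sets and sites in each term are deterministic. The $W_i$ are pairwise disjoint and $|x_i-p_i|=\ell-1$. The $U_i$ decrease, $v_i,u_i\in U_i\setminus U_{i+1}$ for $i<k$, and $(v_k,u_k)=(x_k,y)$.

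Lemma 3 applies to the family $(Y_i)$ and to every subfamily of $(X_i)$. Using $(1+|X_i|)^{1/2}\le1+|X_i|^{1/2}$ and expanding the product, we get
$$
\mathbb E\prod_i|Y_i|^{1/2}\le C_1^{k+1},\qquad\mathbb E\prod_i(1+|X_i|)^{1/2}\le(1+C_1)^k. \tag{7}
$$

*The factors $X_i$ are small.* Define
$$
\delta:=2m^{-1}\kappa^{(\ell-1)/2},\qquad M_0:=\frac{2(2\ell+1)^d}{m^2\delta},\qquad E_1:=\min\Big(\frac1{2M_0},\frac\delta{4M_0^2}\Big).
$$
Condition on $a_{D\setminus W_i}$. By Proposition 4 and Markov's inequality, each of the events
$$
\{G_0^{W_i}(x_i,p_i)>\delta/2\}\qquad\text{and}\qquad\{\operatorname{tr}G_0^{W_i}>M_0\}
$$
has conditional probability at most $\delta/2$. Outside the second event, $\|G_0^{W_i}\|\le M_0$. For $|z|\le E_1$ this implies
$$
\|G_z^{W_i}-G_0^{W_i}\|\le2|z|M_0^2\le\delta/2 .
$$
Hence $\mathbb P(|X_i|>\delta\mid a_{D\setminus W_i})\le\delta$.

Set $\varepsilon_i=\delta+\mathbf 1_{\{|X_i|>\delta\}}$, so that $|X_i|\le\varepsilon_i(1+|X_i|)$. The variable $\varepsilon_i$ depends only on $a_{W_i}$, and the $W_i$ are disjoint. Removing the factors one at a time by conditioning, we obtain
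$$
\mathbb E\prod_i\varepsilon_i^{1/2}\le(2\delta)^{k/2}. \tag{8}
$$

*Conclusion.* The function $s\mapsto s^{1/6}$ is subadditive. Hölder's inequality with three factors, together with (7) and (8), gives
$$
\mathbb E\,|G^U(x,y)|^{1/6}\le C_1^{1/3}\Big[K(2\delta)^{1/6}(1+C_1)^{2/3}\Big]^k .
$$
Now $K$ is polynomial in $\ell$, while $\delta$ is exponentially small. Choose $\ell=\ell(d,\sigma)$ so that the bracket is at most $1/2$. This proves the first claim.

*Strong disorder.* For $x\ne y$ one has
$$
G^U(x,y)=G^U(x,x)\sum_{x'\sim x}G^{U\setminus\{x\}}(x',y).
$$
Iterate this $k=|x-y|$ times and apply Lemma 3 to each term. For every $z$ we get $\mathbb E|G^U(x,y)|^{1/2}\le C_1(2dC_1)^k$. Choose $\sigma_0(d)$ so that $2dC_1\le1/2$ for $\sigma\ge\sigma_0(d)$, and use Jensen's inequality. ∎

### A.2 Proof of Theorem 5

We adapt the passage from fractional moments to eigenfunctions in [1]. Since $Q_I\le1$, we may assume $x\ne y$. Let
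$$
\nu_x:=\sum_i\varphi_i(x)^2\delta_{\lambda_i},\qquad\psi(E):=\sum_{x'\sim x}G_E^{D\setminus\{x\}}(x',y).
$$
Neither $\psi$ nor the spectrum of $A_{D\setminus\{x\}}$ depends on $a_x$. By (F2), the measure $\nu_x$ almost surely gives no mass to this finite spectrum. The eigenvalue equation off $x$ then gives $\varphi_i(y)=\psi(\lambda_i)\varphi_i(x)$ whenever $\varphi_i(x)\ne0$. Therefore
$$
Q_I(x,y)=\int_I|\psi|\,d\nu_x\qquad\text{and}\qquad\int\psi^2d\nu_x\le1 .
$$
Since $\nu_x$ is a probability measure, $\int|\psi|^{23/12}d\nu_x\le1$. The Cauchy–Schwarz inequality thus yields $Q_I(x,y)^2\le\int_I|\psi|^{1/12}d\nu_x$.

Let $I$ be a bounded interval on which Lemma 9 holds. Apply (5) with $S=\{x\}$ and $\tau=h$, then (F2), and then the Cauchy–Schwarz inequality and (5) with $\tau=2h$:
$$
\begin{aligned}
\mathbb E\,Q_I(x,y)^2&\le\frac1h\int_I\mathbb E\big[e^{h|a_x|/\sigma^2}|\psi(E)|^{1/12}\big]\,dE\\
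&\le\frac eh\int_I\big(\mathbb E|\psi(E)|^{1/6}\big)^{1/2}dE\ \le\ C|I|\,e^{-\gamma_1|x-y|/2}.
\end{aligned} \tag{9}
$$
The first claim follows with $E_0=E_1/2$.

If $\sigma\ge\sigma_0(d)$, then (9) holds for $I=[0,E_*]$ with any $E_*>0$. Since $A\succeq0$, we also have
$$
Q_{(E_*,\infty)}(x,y)^2\le\nu_x((E_*,\infty))\le\frac{b+|a_x|}{E_*}.
$$
Take expectations and choose $E_*=e^{\gamma_1|x-y|/4}$. ∎

### A.3 Proof of Proposition 6

Choose $\varepsilon\in(0,\mu/2]$ and a cube $\Lambda$ of fixed side such that $\lambda_{\min}(L_\Lambda)+\varepsilon\le E$. Let $\mathcal S$ be the set of potentials such that $|\widetilde V_x(s)|\le\varepsilon s^2/2$ for all $s\in\mathbb R$ and $x\in\Lambda$.

The function $s\mapsto\widetilde V_x(s)/s^2$ is a centered Gaussian element of the separable Banach space $\mathcal C_0(\mathbb R)$. Its law charges every ball centered at the origin, so $\mathbb P(V\in\mathcal S)>0$. This probability does not depend on $N$.

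Consider the model with elasticity $L^-=L-\varepsilon\mathbf 1_\Lambda$ and with no potential on $\Lambda$. Let $\mathcal K^-$ be the corresponding set and $A^-=L^-+\mathbf 1_{D\setminus\Lambda}V''(0)$. Both are independent of $(V_x)_{x\in\Lambda}$. On $\mathcal S\cap\mathcal K^-$ we have $V\in\mathcal K$ and $L+V''(0)\succeq A^-\succeq0$. Using (2) for both models,
$$
\mathbb P(V^{\widehat u}\in\mathcal S)\ge\mathbb P(V\in\mathcal S)\,\frac{\mathbb E[\det A^-\,\mathbf 1_{\mathcal K^-}]}{\det L}=\mathbb P(V\in\mathcal S)\,\frac{\det L^-}{\det L}.
$$
The last ratio is at least $2^{-|\Lambda|}$, because $L^-\succeq L/2$ and $L-L^-$ has rank $|\Lambda|$.

When $V^{\widehat u}\in\mathcal S$, one has $|a_x|\le\varepsilon$ on $\Lambda$, and hence $\lambda_{\min}(A_\Lambda)\le E$. The torus contains a number of order $n$ of disjoint, mutually non-adjacent translates of $\Lambda$. By the min-max principle, $\#\{i:\lambda_i\le E\}$ is at least the number of translates $\Lambda'$ with $\lambda_{\min}(A_{\Lambda'})\le E$. Taking expectations proves the claim. ∎

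### A.4 Proof of Corollary 7

Identify $D$ with a cube centered at the origin. Along the chosen subsequence, couple the fields so that $a\to a^\infty$ coordinatewise almost surely. Finitely supported vectors form a core for $A_\infty$, so $A\to A_\infty$ in the strong resolvent sense.

Let $Q_\infty(x,y)=\liminf Q_{[0,E_0)}(x,y)$. Then $|f(A_\infty)(x,y)|\le Q_\infty(x,y)$ for every continuous $f$ with $|f|\le\mathbf 1_{(-\infty,E_0)}$. By bounded convergence, the same holds for $f(\lambda)=e^{it\lambda}\mathbf 1_{\{\lambda<E_0\}}$, for all $t$. Fatou's lemma and Theorem 5 give $\sum_yQ_\infty(x,y)<\infty$ almost surely. The RAGE theorem [4, Chapter 2] then excludes continuous spectrum below $E_0$. This includes the case $E_0=\infty$.

Now let $d=1$. The field $a^\infty$ is stationary and integrable. By the exponential bound in (5), inequality (4) with $t\in[0,h]\delta_0$ passes to the limit for nonnegative bounded continuous local $F$. It then holds as an inequality between measures. Averaging over $t$ shows that a Borel set has probability zero if its sections in the variable $a_0^\infty$ are Lebesgue null. So the conditional law of $a^\infty_0$, given the other coordinates, is absolutely continuous.

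Up to null sets, shift-invariant events are measurable with respect to those other coordinates. Almost every ergodic component therefore has the same property, and (F5) applies to it. ∎

### A.5 Proof of Theorem 8

Fix $B$. All error terms below are uniform in $E\in J$. Choose disjoint cubes $\Lambda_j\subset D$ of side $\lfloor(\log n)^2\rfloor$ that cover all but $o(n)$ sites, and let $|\Lambda|$ be their common volume. Let $\mathcal N_j(I)$ be the number of eigenvalues of $A_{\Lambda_j}$ in $I$. Define $\widetilde\xi$ as $\xi=\xi_{N,E}$ was defined, with $\bigoplus_jA_{\Lambda_j}$ in place of $A$. Then
$$
\widetilde\xi(B)=\sum_jX_j,\qquad X_j:=\mathcal N_j(E+B/n).
$$

**Step 1: reduction to cubes.** This step follows [20]. We claim that
$$
\mathbb E\,|\xi(f)-\widetilde\xi(f)|\to0\qquad\text{for every }f\in L^1(\mathbb R). \tag{10}
$$
By (6), both processes have intensity at most $e/h$. It is therefore enough to treat the functions $f(s)=\operatorname{Im}(s-\zeta)^{-1}$ with $\operatorname{Im}\zeta>0$, whose span is dense in $L^1$.

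With $z=E+\zeta/n$, one has $\xi(f)=n^{-1}\sum_x\operatorname{Im}G_z^D(x,x)$, and similarly for $\widetilde\xi$. Call $x\in\Lambda_j$ interior if its distance to $D\setminus\Lambda_j$ exceeds $(\log n)^{3/2}$. The other sites of $D$ number $o(n)$, so by (6) they contribute $o(1)$. For an interior site, the resolvent identity gives
$$
|G_z^D(x,x)-G_z^{\Lambda_j}(x,x)|\le(\operatorname{Im}z)^{-11/6}\sum_{p\in\Lambda_j,\ v\notin\Lambda_j,\ p\sim v}|G_z^{\Lambda_j}(x,p)|^{1/6}.
$$
By Lemma 9, the right side has expectation $O(n^2|\Lambda|e^{-\gamma_1(\log n)^{3/2}})=o(1)$. This proves (10).

**Step 2: concentration on a larger scale.** Let $\eta=n^{-1/5}$. Let $\chi$ be a smooth probability density supported in $[0,1]$ and symmetric about $1/2$, and let $\chi_\eta=\eta^{-1}\chi(\cdot/\eta)$. Set
$$
T(E):=\frac1n\sum_j\operatorname{tr}\chi_\eta(A_{\Lambda_j}-E),\qquad\bar T(E):=\mathbb E\,T(E).
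$$
By (6), $0\le\bar T\le e/h$. Each partial derivative of $T(E)$ in $a$ is $O(n^{-1}\eta^{-2})$. Its Lipschitz constant is thus $O(n^{-1/10})$. By (F1), $T(E)-\bar T(E)\to0$ in every $L^p$ with $p<\infty$, uniformly in $E\in\mathbb R$.

**Step 3: comparing the two scales.** Fix $k\ge1$ and let
$$
S_k:=\sum_{j_1,\dots,j_k\text{ distinct}}\mathbb E\prod_{i=1}^kX_{j_i}.
$$
Apply (4) with $t=\sum_it_i\mathbf 1_{\Lambda_{j_i}}$, where $t_i\in[0,\eta]$. Replacing $a$ by $a-t$ lowers the spectrum of $A_{\Lambda_{j_i}}$ by exactly $t_i$.

On the event $\{\max_x|a_x|\le\log n\}$, one has $|\langle t,a\rangle|\le k\eta|\Lambda|\log n=o(1)$. By (F1), the complement of this event has probability smaller than any power of $1/n$. The same is true of its contribution to (4), by the Cauchy–Schwarz inequality, (5), and the bound $\mathcal N_j\le|\Lambda|$. Uniformly in the Borel sets $I_i$ and in the $t_i$, we get
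$$
\mathbb E\prod_i\mathcal N_{j_i}(I_i)\le(1+o(1))\,\mathbb E\prod_i\mathcal N_{j_i}(I_i+t_i)+o(n^{-k}). \tag{11}
$$

Define $Y_j^\pm:=\int\mathcal N_j(E+B/n\pm t)\,\chi_\eta(t)\,dt$. Use (11) first with $I_i=E+B/n$ and then with $I_i=E+B/n-t_i$. Average each $t_i$ against $\chi_\eta$ and sum over the distinct indices. This gives
$$
(1-o(1))\,\mathbb E\sum_{\rm distinct}\prod_iY^-_{j_i}-o(1)\ \le\ S_k\ \le\ (1+o(1))\,\mathbb E\Big(\sum_jY_j^+\Big)^k+o(1).
$$
An eigenvalue $\lambda$ contributes $n^{-1}\int_B\chi_\eta(\pm(\lambda-E-s/n))\,ds$ to $Y_j^\pm$. By the symmetry of $\chi$, we have deterministically
$$
\sum_jY_j^+=|B|\,T(E)+O(n^{-1}\eta^{-2}),\qquad\sum_jY_j^-=|B|\,T(E-\eta)+O(n^{-1}\eta^{-2}).
$$
Also $\max_jY_j^-=O(|\Lambda|/(n\eta))=o(1)$. The terms of $(\sum_jY_j^-)^k$ with a repeated index sum to at most $k^2\max_jY_j^-\,(\sum_jY_j^-)^{k-1}$. Step 2 now yields
$$
\big(|B|\,\bar T(E-\eta)\big)^k-o(1)\ \le\ S_k\ \le\ \big(|B|\,\bar T(E)\big)^k+o(1). \tag{12}
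$$

**Step 4: the good energies.** Take $k=1$ and $B=[0,1]$ in (12). It shows that $\bar T(E)-\bar T(E-\eta)\ge-o(1)$ uniformly. The integral of this difference over $J$ is at most $e\eta/h$, by telescoping. Hence
$$
\epsilon_N:=\int_J|\bar T(E)-\bar T(E-\eta)|\,dE\to0 .
$$
Let $\mathcal G_N$ be the subset of $J$ where the integrand is at most $\sqrt{\epsilon_N}$. It does not depend on $B$ or $k$, and $|J\setminus\mathcal G_N|\le\sqrt{\epsilon_N}$. For every fixed $B$ and $k$, uniformly on $\mathcal G_N$,
$$
S_k=\big(|B|\,\bar T(E)\big)^k+o(1). \tag{13}
$$

**Step 5: multiple points.** Let $S_k'$ be the $k$-th factorial moment of $X':=\sum_j\mathbf 1_{\{X_j\ge1\}}$. Then
$$
0\le S_k-S_k'\le k\sum_{\rm distinct}\mathbb E\Big[X_{j_1}(X_{j_1}-1)\prod_{i\ge2}X_{j_i}\Big].
$$
Enclose $B$ in a bounded interval. Apply (5) to each summand, with $S=\bigcup_i\Lambda_{j_i}$ and $\tau=h/(k|\Lambda|)$. The average over $t$ factorizes over the cubes. By (F4), each summand is $O((|\Lambda|^2/n)^{k+1})$. There are at most $n^k$ summands, so $S_k-S_k'\to0$. For $k=1$, this says that $\mathbb E|\widetilde\xi(B)-X'|\to0$.

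By (13), all factorial moments of $X'$ agree asymptotically with those of a Poisson variable of mean $|B|\bar T(E)$. These means are bounded. The method of moments, applied along subsequences, gives convergence in total variation, uniformly on $\mathcal G_N$. By (10), the same holds for $\xi(B)$.

Finally, (10) and (13) give $\mathbb E\,\xi(B)=|B|\bar T(E)+o(1)$ on $\mathcal G_N$. In particular $\rho_N=\bar T+o(1)$ there, which proves the first assertion. The means and the void probabilities of all finite unions of bounded intervals converge along the subsequence in the statement. The second assertion follows by Kallenberg's criterion [19]. ∎

## Appendix B. Auxiliary results

### B.1 Concentration

**(F1)** Let $a$ have density $q\,p_\sigma$ with $q$ log-concave, and let $F$ be $K$-Lipschitz for the Euclidean norm. Then
$$
\mathbb E\,e^{F(a)-\mathbb EF(a)}\le e^{\sigma^2K^2/2}.
$$
This follows from the logarithmic Sobolev inequality of [8] by Herbst's argument.

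### B.2 Spectral estimates

In (F2)–(F4), $M$ is an arbitrary deterministic real symmetric matrix.

**(F2) Spectral averaging** [23]. If $\nu^t$ is the spectral measure of $\delta_x$ for $M-t\,\delta_x\delta_x^\top$, then $\int_{\mathbb R}\nu^t\,dt$ is the Lebesgue measure.

**(F3) A priori bound** ([2]; [4, Chapter 8]). Let the coordinates of $t$ be independent and uniform on $[0,\tau]$ at the sites $x,y$, which may coincide, and zero elsewhere. There is an absolute constant $C_0$ such that
$$
\mathbb E\,|(M-t-z)^{-1}(x,y)|^{1/2}\le C_0\,\tau^{-1/2}
$$
for all non-real $z$. With the convention of Section 2.2, Fatou's lemma extends this to real $z$.

**(F4) Wegner and Minami estimates** [10, 20]. Let $M$ have size $v$, and let all coordinates of $t$ be independent and uniform on $[0,\tau]$. The number $\mathcal N$ of eigenvalues of $M-t$ in a bounded interval $I$ satisfies
$$
\mathbb E\,\mathcal N\le\frac{v|I|}\tau,\qquad\mathbb E\,\mathcal N(\mathcal N-1)\le\pi^2\Big(\frac{v|I|}\tau\Big)^2 .
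$$

**(F5) Dimension one** ([22, 23]; see [4, Chapter 12]). Let $(a_x)_{x\in\mathbb Z}$ be stationary and ergodic, with $\mathbb E|a_0|<\infty$. Suppose that the conditional law of $a_0$ given the other coordinates is almost surely absolutely continuous. Then $-\Delta+a$ almost surely has pure point spectrum. This combines Kotani's theorem, which gives a positive Lyapunov exponent at almost every energy, with the Simon–Wolff criterion.
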